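\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\setlist[enumerate]{label={\bf(\roman*)}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\ep}{\epsilon}
\newcommand{\OO}{\mathcal O}
\newcommand{\K}{\mathcal K}
\newcommand{\Sy}{\mathcal S}
\newcommand{\ab}{\mathbf a}
\newcommand{\eb}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\nn}{\mathfrak n}
\newcommand{\sing}{\mathfrak s}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Evaporation of Solitary Waves]{Complete Evaporation of Radiating Solitary Waves in Mass-in-Mass and Diatomic FPUT Lattices}
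\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A long solitary pulse in a mass-in-mass (MiM) or diatomic Fermi-Pasta-Ulam-Tsingou (FPUT) lattice resonates with the optical band and emits an exponentially small ripple. Faver and Wright conjectured that the diatomic lattice has solutions that resemble solitary waves for very long times and yet converge to zero. We prove this conjecture, and its MiM analogue, for an open set of mass ratios accumulating at $0$. The solutions have finite energy, start close to a KdV soliton, and are described for all positive times. The pulse keeps its $\sech^2$ shape, its height is asymptotic to an explicit multiple of $(\log t)^{-2}$, and all of its energy passes into the optical band. The proof first constructs the emitted wake as an exact global solution. It then works backward from infinite time and locks the pulse to the phase of this wake.
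\end{abstract}

\maketitle

\section{Introduction}

\subsection{The lattices}
We study two infinite chains whose $j$th cell contains a particle of mass $1$ at $U_j$ and a particle of mass $\mu>0$ at $\widetilde U_j$. The nonlinear springs have the cubic FPUT potential $V(r)=r^2/2+r^3/3$. In the \emph{MiM lattice} the second particle is a resonator, attached to the first by a linear spring of stiffness $\kappa>0$:
\[
\ddot U_j=V'(U_{j+1}-U_j)-V'(U_j-U_{j-1})+\kappa(\widetilde U_j-U_j),\qquad
\mu\ddot{\widetilde U}_j=\kappa(U_j-\widetilde U_j).
\]
In the \emph{diatomic lattice}, for which we set $\kappa=1$, the particles alternate:
\[
\ddot U_j=V'(\widetilde U_j-U_j)-V'(U_j-\widetilde U_{j-1}),\qquad
\mu\ddot{\widetilde U}_j=V'(U_{j+1}-\widetilde U_j)-V'(\widetilde U_j-U_j).
\]
Put $\nu:=\sqrt{\kappa/\mu}$ and, in the respective cases,
\begin{align*}
u_j&:=\big(U_{j+1}-U_j,\ \sqrt\kappa(U_j-\widetilde U_j),\ \dot U_j,\ \sqrt\mu\,\dot{\widetilde U}_j\big),
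&D(k)&:=\begin{bmatrix}e^{ik}-1&0\\ \sqrt\kappa&-\nu\end{bmatrix},&\nn&:=1,\\
u_j&:=\big(\widetilde U_j-U_j,\ U_{j+1}-\widetilde U_j,\ \dot U_j,\ \sqrt\mu\,\dot{\widetilde U}_j\big),
&D(k)&:=\begin{bmatrix}-1&\nu\\ e^{ik}&-\nu\end{bmatrix},&\nn&:=2.
\end{align*}
Both systems then read
\begin{equation}\label{lattice}
\dot u=J\big(u+N(u,u)\big),\qquad J(k):=\begin{bmatrix}0&D(k)\\-D(k)^*&0\end{bmatrix}.
\end{equation}
Here $J$ is the difference operator with symbol $J(k)$, and the $i$th component of $N(u,w)$ is $u_iw_i$ for $i\le\nn$ and $0$ otherwise. The energy $\sum_jh(u_j)$, where $h(u):=\frac12u\cdot u+\frac13N(u,u)\cdot u$, is conserved. Solutions that are small in $\ell^2$ at one time are therefore global and remain small.

Let $\omega_-^2\le\omega_+^2$ be the eigenvalues of $DD^*$. We take the optical frequency $\omega_+$ positive and the acoustic frequency odd:
\[
\omega_-(k):=\frac{2\nu\sin(k/2)}{\omega_+(k)}=c_0k-\gamma k^3+\OO(k^5).
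\]
The speed of sound $c_0$ equals $(\nn(1+\mu))^{-1/2}$.

\subsection{Solitary waves, nanopterons, and radiating solitary waves}
Long waves in periodic lattices follow the KdV equation for long but finite times \cite{gmwz}. For \eqref{lattice} the KdV soliton has speed $c_0+\gamma\ep^2$ and profile $\sigma_\ep\ab$, where
\[
\sigma_\ep(\xi):=\frac{3\gamma}{c_0}\ep^2\sech^2\Big(\frac{\ep\xi}2\Big)
\]
and $\ab:=(1,0,-c_0,-c_0\sqrt\mu)$ or $\ab:=(1,1,-2c_0,-2c_0\sqrt\mu)$, respectively.

Some optical wave has the same phase speed as this soliton. As a result, the traveling waves that one can construct are usually \emph{nanopterons}, which consist of a localized core and a tiny periodic ripple. Faver \cite{faver} built them in the MiM lattice with small resonator mass, following Faver and Wright \cite{fw} and Hoffman and Wright \cite{hw} in the diatomic lattice. Faver and Hupkes \cite{fh} obtained exponentially small ripples. Genuine MiM solitary waves exist at the antiresonances of Kevrekidis, Stefanov, and Xu \cite{ksx}; see Faver, Goodman, and Wright \cite{fgw}.

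A nonzero ripple has infinite energy, so nanopterons do not tell us the fate of a pulse of finite energy. In simulations such a pulse sheds a wake and slowly shrinks \cite{gsww,fgw}. Faver and Wright \cite{fw} conjectured ``the existence of metastable solutions which look for very long times like localized solitary waves but eventually converge to zero.''

The approximation theorems of \cite{gmwz,hadw} expire before any decay is visible, and even the rate has been unclear. The numerical study \cite{gsww} proposed algebraic decay. Wright \cite{wright} proved exponential decay in a linear model with a pulse of fixed width and speed, and observed that no full system with radiating solitary waves had been treated rigorously. The attenuation law of \cite{hmww} for random lattices is formal. So are the classical energy balance arguments of Segur and Kruskal \cite{sk}, who predicted logarithmic decay of $\phi^4$ breathers, and of Benilov, Grimshaw, and Kuznetsova \cite{bgk} for the fifth-order KdV equation.

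\subsection{The admissible lattices}
Under condition (i) below there is a unique $k_*>0$ with $\omega_+(k_*)=c_0k_*$. The strength of the emission at this wave number is measured by a Stokes constant $\Theta\ge0$, which we define by an explicit Volterra equation in Section \ref{stokes section}.

\begin{hypothesis}\label{hyp}
The lattice has the following properties.
\begin{enumerate}
\item $\kappa>16\mu$ in the MiM case, and $\mu<1/4$ in the diatomic case.
\item $\omega_+''(k_*)>0$.
\item $\Theta\ne0$.
\end{enumerate}
\end{hypothesis}

Condition (i) excludes nontrivial three-wave resonances. Condition (ii) makes the wake spread instead of focus. For small $\mu$ it reads, to leading order, $\cos k_*>0$ in the MiM case and $\cos k_*<0$ in the diatomic case. Condition (iii) is generic, as we prove in Appendix \ref{generic appendix}.

\begin{proposition}\label{generic}
In the diatomic lattice, $\Theta$ vanishes only on a discrete set of $\mu\in(0,1]$. In the MiM lattice, for each $\nu>4$, it vanishes only on a discrete set of $\mu>0$. For the diatomic lattice, and for the MiM lattice with $\kappa$ outside a discrete set, the set of $\mu$ satisfying Hypothesis \ref{hyp} is open and has $0$ in its closure.
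\end{proposition}

\subsection{Evaporation and the main result}
Let $\Pi_+$ be the projection in $\ell^2$ onto the optical band, and set
\[
C_*:=\frac{16\pi^2\gamma^2k_*^8\,\Theta}{\nn\,(c_0-\omega_+'(k_*))}.
\]
A sharper form of the following result appears as Theorem \ref{precise}.

\begin{theorem}\label{main}
Assume Hypothesis \ref{hyp}. There are $C,\ep_\star>0$ such that for each $\ep_0\in(0,\ep_\star)$ there exist a solution $u\in C^1([0,\infty),\ell^2)$ of \eqref{lattice} and smooth functions $\ep(t)$ and $X(t)$, with $\ep(0)=\ep_0$, for which the following hold.
\begin{enumerate}
\item The solution starts near the KdV soliton, whose $\ell^2$ norm has order $\ep_0^{3/2}$:
\[
\|u(0)-\sigma_{\ep_0}(\cdot-X(0))\ab\|_{\ell^2}\le C\ep_0^2.
\]
\item For all $t\ge0$, the difference $u(t)-\sigma_{\ep(t)}(\cdot-X(t))\ab$ is at most $C\ep(t)^3$ in $\ell^\infty(\Z)$ and at most $C\ep(t)^{5/2}$ in $\ell^2(j\ge X(t))$.
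\item We have $\dot\ep=-(C_*+o(1))\ep^{-2}e^{-2\pi k_*/\ep}$, where $o(1)\to0$ as $\ep\to0$. Consequently $2\pi k_*/\ep(t)=\log t+4\log\log t+\OO(1)$ as $t\to\infty$, the solution tends to $0$ in $\ell^\infty$, and its first component satisfies
\[
\lim_{t\to\infty}(\log t)^2\sup_j|u_{j,1}(t)|=\frac{12\pi^2\gamma k_*^2}{c_0}.
\]
\item All of the energy becomes optical: $\|(1-\Pi_+)u(t)\|_{\ell^2}\to0$ as $t\to\infty$.
\end{enumerate}
\end{theorem}

This proves the conjecture of Faver and Wright under Hypothesis \ref{hyp}. To our knowledge it is the first proof, in any nonlinear Hamiltonian system, that exponentially small radiation can destroy a solitary wave completely.

The main difficulty is the infinite time interval. The wake eventually holds arbitrarily more energy than the pulse, so it is not a small perturbation in the energy norm, and one must rule out that it ever forms a new and faster pulse. The theorem constructs particular solutions. It makes no claim about all data near the soliton; see Section \ref{future}.

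\subsection{Remarks on notation}
\begin{itemize}
\item The lattice is fixed. Large constants $C$ and small constants $b>0$ may depend on it, and may change from line to line.
\item We use $\hat f(k):=\int f(\xi)e^{-ik\xi}\,d\xi$ and identify multipliers with their symbols. The shift $\mathsf S$ has symbol $e^{ik}$. The componentwise product of vectors is $p.q$.
\item $\OO(t^{p+})$ means $\OO(t^{p'})$ for every $p'>p$.
\item $\psi$ is a smooth nondecreasing function, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$.
\end{itemize}

\section{The Traveling Wave Problem}

\subsection{The traveling wave equations}
Let $v:=\omega_+'$. The next lemma is proved in Appendix \ref{dispersion appendix}.

\begin{lemma}\label{dispersion}
Under Hypothesis \ref{hyp}(i), for all real $k$ and $l$,
\[
|\omega_-'(k)|\le c_0-b\sin^2(k/2),\quad
|\omega_+(k+l)-\omega_+(k)|\le\tfrac12|\omega_-(l)|,\quad
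\min\omega_+>2\max|\omega_-|.
\]
In particular $\gamma>0$, $|v|\le c_0/2$, and $2\min\omega_+>\max\omega_+$.
\end{lemma}

Write $J(k)=-i\sum_\omega\omega(k)\pi_\omega(k)$, where $\omega$ runs over $\pm\omega_-$ and $\pm\omega_+$. The rank one projections $\pi_\omega$ are $4\pi$-periodic and analytic near $\R$, and $\pi_{\omega_-}(0)=\ab\ab^T/(2\nn)$. Near $k_*$ we write $\pi_{\omega_+}=\eb\eb^*$ with $\eb(k)$ an analytic unit vector. For small $\ep>0$, define
\[
c:=c_0+\gamma\ep^2,\qquad \delta:=e^{-\pi k_*/\ep},
\]
and let $k_c=k_*+\OO(\ep^2)$ be the solution of $\omega_+(k_c)=ck_c$.

A traveling wave $u_j=Z(j-ct)$ satisfies $(c\partial_\xi+J)Z=-JN(Z,Z)$. Formally, this is
\[
Z=\K N(Z,Z),\qquad \K(k):=\sum_\omega\frac{\omega(k)}{ck-\omega(k)}\pi_\omega(k).
\]
In the strip $|\im k|\le\ep/2$ the only singularities of $\K$ are simple poles at $\pm k_c$.

Only the upper left $\nn\times\nn$ block of $\K$ feeds back into $N$. In the diatomic case we translate the second component by $\mu/(1+\mu)$. The block then becomes
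\begin{equation}\label{block}
K_c(k)=\sum_\pm\frac{\omega_\pm^2}{c^2k^2-\omega_\pm^2}P_\pm(k),\qquad P_-+P_+=1,
\end{equation}
where, for the MiM and diatomic lattices respectively,
\[
P_+=\frac{4\sin^2(k/2)-\omega_-^2}{\omega_+^2-\omega_-^2},\qquad
P_+=\frac12\begin{bmatrix}1&-e^{-i\vartheta}\\-e^{i\vartheta}&1\end{bmatrix},\quad
\vartheta:=\arg(1+\mu e^{ik})-\frac{\mu k}{1+\mu}.
\]
In both cases $P_-(k)=P_0+\OO(k^2)$, where $P_0$ is the orthogonal projection onto $\one:=(1,\dots,1)\in\R^\nn$.

\subsection{The Stokes constant}\label{stokes section}
Let $M_0(k):=2\gamma c_0^{-1}k^2K_{c_0}(k)$ and consider
\begin{equation}\label{volterra}
q_0(k)=\frac6{k^3}\int_0^kl(k-l)\,(M_0q_0)(l).(M_0q_0)(k-l)\,dl,\qquad0<k\le k_*.
\end{equation}
Equations of this kind were derived formally by Akylas and Yang \cite{ay}.

\begin{lemma}\label{volterra lemma}
Equation \eqref{volterra} has a unique continuous solution with $q_0=\one+\OO(k^2)$. The number
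\[
\Theta:=q_0(k_*)^*P_+(k_*)q_0(k_*)
\]
is real analytic on $\{\nu>4,\ \mu\ge0\}$ in the MiM case and on $\{0<\mu\le1\}$ in the diatomic case.
\end{lemma}

This lemma and the next two propositions are proved in Appendix \ref{profile appendix}.

\subsection{The core and its ripple}
We remove the poles of $\K$ with the entire function
\[
\chi(k):=1-G(k)-G(-k),\qquad G(k):=\frac{e^{-(k-k_c)^2/\ep^2}}{1+e^{-4k_c^2/\ep^2}}.
\]

\begin{proposition}\label{core}
For small $\ep$ there is $S=S_\ep\colon\R\to\R^4$ such that $S=\chi\K Q$, where $Q:=N(S,S)$, and the following hold for $|\im k|\le\ep/2$.
\begin{enumerate}
\item $|\hat S-\hat\sigma_\ep\ab|\le C\ep^2e^{-3|k|/\ep}$ and $|\hat Q|\le C\ep^3e^{-3|k|/\ep}$. The family extends holomorphically to $|\ep'-\ep|\le b\ep$, with the same strip and the same right sides.
\item $|\hat Q(k)|\le C\delta e^{C|k-k_c|/\ep}$ and
$|\eb(k_c)^*\hat Q(k_c)|=48\pi\gamma^2c_0^{-2}k_*^3\big(\sqrt{\Theta/2}+o(1)\big)\delta$.
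\end{enumerate}
\end{proposition}

Part (i) and Cauchy's estimates give
\begin{equation}\label{core bounds}
|\partial_\xi^j\partial_\ep^m(S-\sigma_\ep\ab)|\le C_{j,m}\ep^{3+j-m}e^{-\ep|\xi|/2},\qquad
E(\ep):=\int h(S)\,d\xi=\frac{24\nn\gamma^2}{c_0^2}\ep^3+\OO(\ep^4),
\end{equation}
and the expansion of $E$ may be differentiated.

Next we let the core interact with the linear traveling wave
\[
\Phi_A(\xi)=\Phi_{\ep,A}(\xi):=2\re\big(A\,\eb(k_c)e^{ik_c\xi}\big),\qquad A\in\C.
\]

\begin{proposition}\label{ripple}
There are complex numbers $\Gamma(\ep)$ and $\tau(\ep)=1+\OO(\ep)$, and real functions $Y=Y_{\ep,A}$, such that the following hold for $|A|\le\delta/\ep$.
\begin{enumerate}
\item The residual $\varrho:=(c\partial_\xi+J)(S+Y)+JN(S,S+2\Phi_A+2Y)$ satisfies $|\varrho|\le\delta^{1.55}e^{-\ep|\xi|/4}$.
\item $|Y|\le\ep^{-C}\delta e^{\ep\xi/4}$ for $\xi\le0$, and $|\Phi_A+Y-\Phi_{\tau(A-\Gamma)}|\le\ep^{-C}\delta e^{-\ep\xi/4}+\delta^2$ for $\xi\ge0$.
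\item $|\partial_\xi Y|+|\partial_\ep Y|+\delta|\nabla_AY|\le\delta^{0.9}\min\{e^{\ep\xi/4},e^{\ep\xi/200}\}$.
\item $|\int\nabla h(S)\cdot(\Phi_A+Y)\,d\xi|\le\delta^{3/2}$.
\item $(c-v(k_c))|\Gamma|^2=(C_*+o(1))\ep^{-2}\delta^2E'(\ep)$. Also $|\partial_\ep^m\Gamma|\le C_m\ep^{-3m}\delta$ and $|\tau'|\le C$.
\end{enumerate}
\end{proposition}

Thus a ripple of amplitude $A$ behind the core is accompanied by one of amplitude $\tau(A-\Gamma)$ ahead of it. Spontaneous emission corresponds to $A=\Gamma$.

\subsection{Linearizing at the core}
We will solve backward in time, so our weight grows to the left:
\[
\|r\|_{\ep,X}:=\|e^{-a(\cdot-X)}r\|_{\ell^2},\qquad a:=\ep/100.
\]
Appendix \ref{linear appendix} proves the next result by the method of Friesecke and Pego \cite{fp}.

\begin{proposition}\label{linear}
Let $X(t)=X(0)+ct$, let $Z_1:=\partial_\xi S(\cdot-X(t))$ and $Z_2:=\partial_\ep S(\cdot-X(t))$, and write $\|\cdot\|$ for $\|\cdot\|_{\ep,X(t)}$. Then $|\alpha_1|+|\alpha_2|\le\ep^{-C}\|\alpha_1Z_1+\alpha_2Z_2\|$. Moreover, every solution of
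\[
\dot r=Jr+2JN\big(S(\cdot-X(t)),r\big)
\]
satisfies $\|r(t)\|\le\ep^{-C}\|r(0)\|$ for $0\le-t\le\ep^{-6}$. If in addition $-t\ge\ep^{-9/2}$, then $r(t)$ lies within $\delta^{1/2}\|r(0)\|$ of the span of $Z_1$ and $Z_2$.
\end{proposition}

\subsection{The evaporation strategy}
Energy balance predicts the trajectory of the pulse, and hence the whole wake. We construct that wake first, as an exact global solution $W$ with no pulse in it. We then insert the pulse at a large time $T$, cut off $W$ ahead of it, and solve backward.

In backward time the pulse moves into $W$ and absorbs it. On the side that the pulse has not yet reached, the solution agrees with $W$ to exponential accuracy. On the other side almost nothing is left, and energy conservation suffices. We therefore need no stability theory for a small pulse beside a much more energetic wave.

Absorption requires the pulse to stay in phase with $W$. Perfect absorption is a degenerate equilibrium of the phase equation. We make the wake stronger by the factor $(1+t^{-1/10})^{1/2}$, which creates a saddle, and we follow this saddle by a shooting argument.

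Several ingredients have precedents. Phase locking of a soliton to a chirped wave is known in physics as autoresonance \cite{amt}. Backward construction combined with shooting is used for multi-solitons in \cite{cmm}. The idea of subtracting a small exact solution before introducing exponential weights is Mizumachi's \cite{miz}.

\section{The Wake}

From now on we assume Hypothesis \ref{hyp}. Fix a solution $\bar\ep(t)$, with $\bar\ep(0)$ small, of
\begin{equation}\label{law}
\frac d{dt}E(\bar\ep)=-(\bar c-\bar v)|\bar\Gamma|^2.
\end{equation}
Here $\bar c,\bar k,\bar v,\bar\Gamma,\bar\tau,\bar\delta$ denote $c,k_c,v(k_c),\Gamma,\tau,\delta$ evaluated at $\bar\ep(t)$. Proposition \ref{ripple}(v) gives
\begin{equation}\label{rate}
\dot{\bar\ep}=-(C_*+o(1))\bar\ep^{-2}e^{-2\pi k_*/\bar\ep},\qquad
t=\frac{1+o(1)}{2\pi k_*C_*}\,\bar\ep^4e^{2\pi k_*/\bar\ep}.
\end{equation}
Hence $\bar\ep\asymp1/\log t$, $\dot{\bar\ep}\asymp-\bar\ep^2/t$, and $\bar\delta=t^{-1/2+o(1)}$. For $m\ge1$, the $m$th time derivatives of $\bar\ep$ and $\log\bar\Gamma$ are $\OO(t^{-m+})$. Every power of $1/\bar\ep$ is $\OO(t^{0+})$, a fact that we use without comment. Set
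\[
\eta(t):=t^{-1/20}.
\]

\begin{theorem}\label{wake}
For every large $T_0$ there are a solution $W$ of \eqref{lattice} on $[T_0,\infty)$ and a smooth function $X_*$ with $\dot X_*=\bar c+\OO(t^{-1+})$ that satisfy the following, with constants independent of $T_0$.
\begin{enumerate}
\item $\|W(t)\|_{\ell^\infty}\le Ct^{-1/2}$, $\|W(t)\|_{\ell^2}\le C\bar\ep(T_0)^{3/2}$, and $\|W(T_0)\|_{\ell^2(j\le X_*)}\le C\bar\ep(T_0)^2$.
\item For $|j-X_*|\le t^{1/4}$,
\[
W_j(t)=\sqrt{1+\eta^2}\;\Phi_{\bar\ep,\bar\Gamma}(j-X_*)+\OO(t^{-1+}).
\]
\item $\|W(t)\|_{\ell^2(j\ge X_*)}+\|(1-\Pi_+)W(t)\|_{\ell^2}\to0$ as $t\to\infty$.
\end{enumerate}
\end{theorem}

The proof, in Appendix \ref{wake appendix}, solves a final state problem with a logarithmic phase correction, in the spirit of Ozawa \cite{ozawa}.

\section{The Evaporation Problem}

Throughout this section $T_0$ is large and $t\ge T_0$. The symbol $o(1)$ denotes a quantity that tends to $0$ as $t\to\infty$, uniformly in all other parameters.

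\subsection{The ansatz}
Put $\Lambda(t):=2\log t/\bar\ep(t)$ and
\[
\mathsf A(t,X):=\sqrt{1+\eta^2}\;\bar\Gamma e^{i\bar k(X-X_*)},\qquad
\Psi(t,\ep,X):=(S_\ep+Y_{\ep,\mathsf A(t,X)})(\cdot-X).
\]
The main term in Theorem \ref{wake}(ii) equals $\Phi_{\bar\ep,\mathsf A(t,X)}(j-X)$ for every $X$.

Let $t_0:=T_0$ and $t_{n+1}:=t_n+(\log t_n)^5$. At time $t_n$ we seek a decomposition
\begin{equation}\label{decomp}
\begin{gathered}
u(t_n)=W(t_n)+y_n+\Psi(t_n,\ep_n,X_n)+r_n,\\
\|y_n\|_{\ell^2}\le\exp(-t_n^{3/5}),\qquad\|r_n\|_{\ep_n,X_n}\le t_n^{-3/4},
\end{gathered}
\end{equation}
subject to
\begin{equation}\label{boot}
|\ep_n-\bar\ep(t_n)|\le t_n^{-1/2},\qquad|X_n-X_*(t_n)|\le1,\qquad
\|u(t_n)\|_{\ell^2(j\ge X_n+\Lambda+1)}\le t_n^{-1/20}.
\end{equation}
The term $y_n$ stores the distant tails that are lost when the weight changes with $\ep_n$.

Fix a final time $T=t_{\bar n}$. For a parameter $X_{\bar n}$ with $0\le\bar k(X_{\bar n}-X_*)\le2\eta$ at time $T$, put $\ep_{\bar n}:=\bar\ep(T)$ and let $u$ solve \eqref{lattice} with
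\begin{equation}\label{final data}
u_j(T)=\psi(T^{1/2}+X_{\bar n}-j)\big(W(T)+\Psi(T,\ep_{\bar n},X_{\bar n})\big)_j.
\end{equation}
These data have $\ell^2$ norm $\OO(\bar\ep(T_0)^{3/2})$. Thus $u$ is global and $h(u_j)\asymp|u_j|^2$. Conditions \eqref{decomp} and \eqref{boot} hold at $T$ with $y_{\bar n}=0$, and the energy in $j\ge X_{\bar n}+\Lambda$ is $\OO(T^{-1/2+})$.

\subsection{One step backward in time}

\begin{lemma}\label{step}
Suppose that \eqref{decomp} and \eqref{boot} hold at $t_n$. Freeze $\ep=\ep_n$ and $A=\mathsf A(t_n,X_n)$, and let $\xi:=j-X_n-c(t-t_n)$. Then on $[t_{n-1},t_n]$,
\begin{equation}\label{during}
u=W+y+(S+Y)(\xi)+r,\qquad\|y\|_{\ell^2}\le\exp(-t^{3/5}),\qquad\|e^{-a\xi}r\|_{\ell^2}=\OO(t^{-3/4+}).
\end{equation}
Furthermore \eqref{decomp} holds at $t_{n-1}$, with
\begin{equation}\label{update}
|\ep_{n-1}-\ep_n|+|X_{n-1}-X_n-c(t_{n-1}-t_n)|=\OO(t^{-3/4+}).
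\end{equation}
The new parameters and $y_{n-1}\in\ell^2$ depend continuously on $u(t_n)$, $y_n$, $\ep_n$, and $X_n$.
\end{lemma}

\begin{proof}
Let $\widetilde W=W+y$ solve \eqref{lattice} with $y(t_n)=y_n$. Since $J$ is skew-adjoint and $\|W\|_{\ell^\infty}\le Ct^{-1/2}$,
\begin{equation}\label{y bound}
\|y(t)\|_{\ell^2}\le\exp\big(-t_n^{3/5}+Ct^{-1/2}(t_n-t)\big)\le\exp\big(-t^{3/5}-\tfrac12t^{-2/5}(t_n-t)\big).
\end{equation}
Define $r$ by \eqref{during} and write $\|r\|:=\|e^{-a\xi}r\|_{\ell^2}$. A direct computation gives
\begin{align*}
\dot r&=Jr+2JN(S,r)+F+JN(r,2\widetilde W+2Y+r),\\
F&:=\varrho+2JN(S,\widetilde W-\Phi_A)+JN(Y,2\widetilde W+Y).
\end{align*}
Since $r$ is bounded in $\ell^\infty$, this equation shows that $\|r\|$ is finite and continuous in time. By Theorem \ref{wake} and \eqref{boot}, $\widetilde W-\Phi_A(\xi)=\OO(t^{-1+})$ for $|\xi|\le\Lambda$. Together with \eqref{core bounds} and Proposition \ref{ripple}, this yields $\|F\|=\OO(t^{-0.775+})$.

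Suppose that $\|r\|\le t^{-0.7}$ on some interval $[t',t_n]$. Since $e^{a\Lambda}\le Ct^{0.02}$, we have $|r|\le Ct^{-0.64}$ for $\xi\le3\Lambda$. Hence $u=\OO(t^{-1/2+})$ for $\Lambda\le\xi\le3\Lambda$. The flux identity \eqref{flux} below then shows that $\sum_j\psi(\xi-2\Lambda)h(u_j)$ changes by $\OO(t^{-1+})$ on $[t',t_n]$. With \eqref{boot}, this gives $|u_j|\le Ct^{-1/20}$ for $\xi\ge3\Lambda$. Therefore $\|r\|_{\ell^\infty}\le Ct^{-1/20}$.

Duhamel's formula and Proposition \ref{linear} now give
\[
\sup\|r\|\le\ep^{-C}\big(t^{-3/4}+\sup\|F\|+t^{-1/20}\sup\|r\|\big).
\]
By continuity, \eqref{during} holds on the whole step.

The step has length comparable to $\ep^{-5}$, so the last part of Proposition \ref{linear} applies. If $\alpha_1Z_1+\alpha_2Z_2$ is the orthogonal projection of $r(t_{n-1})$ in the weighted space, then
\[
\|r(t_{n-1})-\alpha_1Z_1-\alpha_2Z_2\|=\OO(t^{-0.77}),\qquad|\alpha_1|+|\alpha_2|=\OO(t^{-3/4+}).
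\]
Put $\ep_{n-1}:=\ep_n+\alpha_2$ and $X_{n-1}:=X_n+c(t_{n-1}-t_n)-\alpha_1$. Then $\mathsf A(t_{n-1},X_{n-1})=A+\OO(t^{-1+})$. By Taylor's theorem and Proposition \ref{ripple}(iii), the new remainder
\[
r':=u(t_{n-1})-\widetilde W(t_{n-1})-\Psi(t_{n-1},\ep_{n-1},X_{n-1})
\]
satisfies $\|r'\|=\OO(t^{-0.77})$. Also $\|r'\|_{\ell^\infty}\le1$.

Finally, at $t=t_{n-1}$ let $r_{n-1}:=\psi(\xi+t^{2/3})r'$ and $y_{n-1}:=y+r'-r_{n-1}$. The old and new weights are comparable on $|\xi|\le t^{2/3}$ by \eqref{update}, and the region $\xi\ge t^{2/3}$ contributes less than any power of $t$. This proves the bound on $r_{n-1}$. Since $\|r'-r_{n-1}\|_{\ell^2}\le\exp(-at^{2/3})$, the bound on $y_{n-1}$ follows from \eqref{y bound}. Each operation is continuous; note that $\alpha_1$ and $\alpha_2$ are pairings of $r$ with exponentially localized sequences.
\end{proof}

\subsection{The equations for the energy and the phase}
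Write $J=\mathsf J_0+\mathsf J\mathsf S-\mathsf J^T\mathsf S^{-1}$ with $\mathsf J_0$ skew-symmetric, and put $f_j:=-\nabla h(u_j)\cdot\mathsf J\nabla h(u_{j+1})$. Then $\partial_th(u_j)=f_{j-1}-f_j$. So for any Lipschitz function $z(t)$,
\begin{equation}\label{flux}
\frac d{dt}\sum_j\psi(j-z)h(u_j)=\sum_j\Big[\big(\psi(j+1-z)-\psi(j-z)\big)f_j-\dot z\,\psi'(j-z)h(u_j)\Big].
\end{equation}

Let $I(z;\ep,A)$ be the quadratic part of the right side when $u_j=\Phi_{\ep,A}(j-z)$ and $\dot z=c$. Let $h^0(\xi)$ and $f^0(\xi)$ be the corresponding quadratic density and flux. The function $I$ is $1$-periodic in $z$, with mean
\[
\int\psi'(\xi)\Big[\int_{\xi-1}^\xi f^0-ch^0(\xi)\Big]\,d\xi.
\]
The bracket is constant by the linear conservation law. The averages of $h^0$ and $f^0$ are $|A|^2$ and $i\eb^*J'(k_c)\eb|A|^2=v(k_c)|A|^2$. Therefore
\begin{equation}\label{average}
I=(v(k_c)-c)|A|^2+c\,\partial_z\mathsf q(z;\ep,A),
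\end{equation}
where $\mathsf q$ is smooth, $1$-periodic in $z$, and quadratic in $A$.

Let $X(t)$ interpolate the points $X_n$ linearly, and define
\begin{gather*}
\varphi:=\bar k(X-X_*),\qquad A_-:=\mathsf A(t,X),\qquad A_+:=\bar\tau(A_--\bar\Gamma),\\
\mathcal E_\pm:=\sum_j\psi(j-X\mp\Lambda)h(u_j)-\mathsf q\big(X\pm\Lambda;\bar\ep,A_\pm e^{\pm i\bar k\Lambda}\big),\qquad
p:=\mathcal E_--\mathcal E_+-E(\bar\ep).
\end{gather*}
The corrections $\mathsf q$ are $\OO(t^{-1+})$. So $\mathcal E_+$ is essentially the energy ahead of the pulse, and $p$ is the excess of the energy of the pulse over its predicted value.

\begin{lemma}\label{energy}
On every step to which Lemma \ref{step} applies,
\[
\dot{\mathcal E}_\pm=-(\bar c-\bar v)|A_\pm|^2+\OO(t^{-1.2}),\qquad
p=E(\ep_n)-E(\bar\ep)+\OO(t^{-0.7}).
\]
\end{lemma}

\begin{proof}
Let $Z:=S+\Phi_A+Y$, with the frozen parameters. By \eqref{during}, \eqref{update}, and Theorem \ref{wake}(ii),
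\begin{equation}\label{local}
u_j=Z(j-X)+\OO(t^{-0.72}),\qquad|j-X|\le\Lambda+3.
\end{equation}
Within distance $3$ of $X\pm\Lambda$, Proposition \ref{ripple}(ii) turns this into $u_j=\Phi_{\bar\ep,A_\pm}(j-X)+\OO(t^{-0.72})$. We also have $\dot X=\bar c+\OO(t^{-1/2})$ and $|\dot\Lambda|+|\dot A_\pm|=\OO(t^{-1+})$. The first claim follows from \eqref{flux} and \eqref{average}.

For the second, fix $\Lambda$ and consider the $1$-periodic function
\[
z\mapsto\sum_j\big(\psi(j-z+\Lambda)-\psi(j-z-\Lambda)\big)h(Z(j-z)).
\]
The wave $Z(j-ct)$ solves \eqref{lattice} up to $\OO(t^{-3/4})$ and is $\OO(t^{-1/2+})$ at the edges of the window. By \eqref{flux}, this function therefore has derivative $\OO(t^{-3/4+})$. Its mean is $E(\ep_n)+\OO(t^{-3/4+})$ by Proposition \ref{ripple}(iv). Now use \eqref{local}.
\end{proof}

Set
\[
m_1:=\frac{2\gamma\bar\ep\bar k}{E'(\bar\ep)}=t^{o(1)},\qquad
m_2:=(\bar c-\bar v)|\bar\Gamma|^2=t^{-1+o(1)},\qquad
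\lambda:=\sqrt{2m_1m_2\eta}=t^{-0.525+o(1)}.
\]
By \eqref{update}, $\dot X=c_0+\gamma\ep_n^2+\OO(t^{-3/4+})$. Hence Lemma \ref{energy} and \eqref{law} give
\[
\dot\varphi=m_1p+\OO(t^{-0.69}),\qquad
\dot p=m_2\Big(|\bar\tau|^2\big|\sqrt{1+\eta^2}\,e^{i\varphi}-1\big|^2-\eta^2\Big)+\OO(t^{-1.2}).
\]
If $|\varphi|\le3\eta$, the second equation is $\dot p=m_2(\varphi^2-\eta^2+o(\eta^2))$.

Introduce $\zeta_1:=\varphi/\eta-1$ and $\zeta_2:=m_1p/(\lambda\eta)$. The logarithmic derivatives of $m_1$, $m_2$, and $\eta$ are $\OO(t^{-1+})$. So, as long as $|\zeta_1|,|\zeta_2|\le2$,
\begin{equation}\label{saddle}
\dot\zeta_1=\lambda\big(\zeta_2+o(1)\big),\qquad\dot\zeta_2=\lambda\big(\zeta_1+\tfrac12\zeta_1^2+o(1)\big).
\end{equation}

\subsection{Solution of the evaporation problem}
Let $\zeta_\pm:=\zeta_1\pm\zeta_2$, and let $\mathcal R$ be the rectangle $|\zeta_+|\le1$, $|\zeta_-|\le1/2$.

\begin{lemma}\label{shoot}
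For every final time $T$, some value of $X_{\bar n}$ in \eqref{final data} keeps $(\zeta_+,\zeta_-)$ in $\mathcal R$ on all of $[T_0,T]$. For this value, \eqref{decomp} and \eqref{boot} hold for every $n\le\bar n$, and $\mathcal E_+=o(\eta^2)$.
\end{lemma}

\begin{proof}
Suppose that the construction has reached $t_n$ and that the trajectory lies in $\mathcal R$ on $[t_n,T]$. There $|X-X_*|\le C\eta$ and $p=\OO(t^{-0.575+})$. By Lemma \ref{energy} and \eqref{update}, $\ep_n-\bar\ep(t_n)=\OO(t_n^{-0.575+})$. Moreover $|A_+|\le C\eta|\bar\Gamma|$, and $\int_t^\infty m_2=E(\bar\ep(t))$ by \eqref{law}. Hence
\[
\mathcal E_+(t)\le\OO(T^{-1/2+})+C\eta(t)^2E(\bar\ep(t))+Ct^{-0.2}=o(\eta^2).
\]
So \eqref{boot} holds at $t_n$ with room to spare, and Lemma \ref{step} provides another step. Thus the construction continues until the trajectory leaves $\mathcal R$, and it depends continuously on $X_{\bar n}$.

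In $\mathcal R$ we have $\zeta_1^2/2\le9/32<1/2$, and \eqref{saddle} reads
\[
\dot\zeta_\pm=\pm\lambda\big(\zeta_\pm+\tfrac12\zeta_1^2+o(1)\big).
\]
In backward time, trajectories therefore cross the sides $\zeta_+=\pm1$ strictly inward and the sides $\zeta_-=\pm1/2$ strictly outward.

At time $T$ we have $\zeta_2=o(1)$ by Lemma \ref{energy}, while $\zeta_1$ ranges over $[-1,1]$. So there is a closed interval of parameters that start in $\mathcal R$ and whose endpoints have $\zeta_-(T)=-1/2$ and $\zeta_-(T)=1/2$. The parameters whose trajectories leave through one of these two sides at a time $t>T_0$ form two disjoint, nonempty, relatively open sets. They cannot cover the interval.
\end{proof}

\begin{theorem}\label{precise}
Assume Hypothesis \ref{hyp}. For every large $T_0$ there is a solution $u\in C^1([T_0,\infty),\ell^2)$ of \eqref{lattice} such that
\begin{equation}\label{final estimate}
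\big\|u(t)-S_{\bar\ep(t)}(\cdot-X_*(t))-1_{\{j\le X_*(t)\}}W(t)\big\|_{\ell^2}\le Ct^{-1/20},\qquad t\ge T_0,
\end{equation}
with $C$ independent of $T_0$. In particular $\|u(t)-W(t)\|_{\ell^2}\to0$.
\end{theorem}

\begin{proof}
The solutions of Lemma \ref{shoot} satisfy \eqref{final estimate} on $[T_0,T]$. For $j\le X+\Lambda+1$ this follows from \eqref{during}, \eqref{boot}, and $|X-X_*|\le C\eta$. For the remaining $j$ it follows from $\mathcal E_+=o(\eta^2)$.

These solutions are bounded in $\ell^2$ uniformly in $t$ and $T$. By the Arzel\`a-Ascoli theorem, a subsequence converges as $T\to\infty$, at each site and locally uniformly in time. The limit solves \eqref{lattice} and is bounded in $\ell^2$, so it is $C^1$ with values in $\ell^2$. It satisfies \eqref{final estimate} by Fatou's lemma. The last claim follows from Theorem \ref{wake}(iii).
\end{proof}

To deduce Theorem \ref{main}, choose $T_0$ with $\bar\ep(T_0)=\ep_0$, take $\ep=\bar\ep$ and $X=X_*$, and translate time by $T_0$. Parts (i), (ii), and (iv) follow from \eqref{final estimate}, \eqref{core bounds}, and Theorem \ref{wake}. Part (iii) follows from \eqref{rate} and (ii).

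\subsection{Additional questions and considerations}\label{future}
Our solutions carry a weak precursor ahead of the pulse. By \eqref{final estimate} its energy is $\OO(t^{-1/10})$, which is smaller than every power of the energy of the pulse. Accordingly, the decay law \eqref{law} is exactly that of spontaneous emission. We do not expect the same picture for an open set of data. A perturbation may create a second, tiny soliton, and the leading pulse would eventually become slower than it. The outcome of such an encounter is an open problem.

We have not treated the case $\omega_+''(k_*)<0$, in which the rays of the wake form a caustic. Nor have we treated the larger masses excluded by Hypothesis \ref{hyp}(i), for which the wake may undergo three-wave resonances. It would also be useful to know whether $\Theta$ ever vanishes in the diatomic lattice with $\mu<1$, or in the MiM lattice away from antiresonance.

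\appendix

\section{The Dispersion Relations}\label{dispersion appendix}

We prove Lemma \ref{dispersion}. Put $s:=4\sin^2(k/2)$.

\subsection{The MiM lattice}
Here $D^*D$ is $\operatorname{diag}(s,0)$ plus a constant matrix. So both eigenvalues are nondecreasing and $1$-Lipschitz in $s$, and $\omega_-^2$ is concave in $s$. It follows that
\[
\nu^2/c_0^2\le\omega_+^2\le\nu^2/c_0^2+4,\qquad\omega_-^2\le c_0^2s,\qquad0\le\partial_s(\omega_-^2)\le\omega_-^2/s.
\]
The last two inequalities give $|\omega_-'|\le c_0|\cos(k/2)|$. For $\nu>4$ we have $\min\omega_+>4c_0\ge2\max|\omega_-|$, and
\[
|\omega_+(k+l)-\omega_+(k)|\le\frac{2c_0}\nu|\sin(l/2)|\le\frac{\sqrt{\nu^2+4}}{\nu^2}|\omega_-(l)|\le\frac12|\omega_-(l)|.
\]

\subsection{The diatomic lattice}
Let $0<\mu\le1$, and restrict to $|k|<\pi$ if $\mu=1$. With $z:=|1+\mu e^{ik}|$ we have $\mu\omega_\pm^2=1+\mu\pm z$ and $2\omega_\pm\omega_\pm'=\mp\sin(k)/z$. Since $z\ge(1+\mu)|\cos(k/2)|$ and $z\ge|\sin k|$,
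\[
(\omega_-')^2=\frac{\mu\omega_+^2\cos^2(k/2)}{4z^2}\le\frac{1+\mu+z}{4(1+\mu)^2},\qquad
|\omega_+'|\le\frac1{2\omega_+}\le\sqrt{\mu/8}<c_0.
\]
The first claim follows from $z^2=(1+\mu)^2-\mu s$. We also see that $k_*$ is a unique and simple root for every $\mu\le1$.

Next, $\min\omega_+^2=2/\mu$ and $\max\omega_-^2=2$, which gives the third claim for $\mu<1/4$. Finally, $\operatorname{dist}(l,2\pi\Z)\le\pi|\sin(l/2)|$ and $|\omega_-(l)|\ge2c_0|\sin(l/2)|$. So the second claim holds with the constant $\frac\pi4\sqrt{\mu(1+\mu)}<\frac12$.

\section{Construction of the Core and the Ripple}\label{profile appendix}

We write $\sigma=\sigma_\ep$. In the weights of Appendices \ref{B1}--\ref{B3}, $|k|$ means $|\re k|$. Put
\[
\jb k:=\ep+|k|,\qquad\sing(k):=1+\frac1{\ep+\big||k|-k_c\big|},\qquad M:=\frac{2\gamma}{c_0}(\ep^2+k^2)\chi K_c=:P_0+M_1.
\]
Near $k=0$ we have $c^2-\omega_-^2/k^2=2c_0\gamma(\ep^2+k^2)+\OO(\jb k^4)$. Lemma \ref{dispersion} and \eqref{block} therefore give, for $|\im k|\le\ep/2$,
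\begin{equation}\label{symbol}
|M_1(k)|\le C\min\{\jb k,1\}^2\sing(k),\qquad
\chi\K=\frac{c_0\,\pi_{\omega_-}(0)}{\gamma(\ep^2+k^2)}+\OO(\ep^{-1}).
\end{equation}
We also use the identities
\begin{equation}\label{sigma hat}
\hat\sigma(k)=\frac{12\pi\gamma k}{c_0\sinh(\pi k/\ep)},\qquad\widehat{\sigma^2}=\frac{2\gamma}{c_0}(\ep^2+k^2)\hat\sigma.
\end{equation}

\subsection{Proof of Proposition \ref{core}(i)}\label{B1}
Let $\mathsf Q$ consist of the first $\nn$ components of $Q$, translated as in \eqref{block}. We must solve $\mathsf Q=(\chi K_c\mathsf Q).(\chi K_c\mathsf Q)$. We work with functions for which $\mathsf Q(-\xi)$ is $\mathsf Q(\xi)$ with its components in reverse order; the equation preserves this class. We require $\hat{\mathsf Q}$ to be continuous on the strip and holomorphic inside, and we use the norm
\[
\sup_{|\im k|\le\ep/2}\ep^{-3}(1+|k|/\ep)^2e^{3|k|/\ep}|\hat{\mathsf Q}(k)|.
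\]
After the scaling $\mathsf Q=\ep^4\widetilde{\mathsf Q}(\ep\xi)$, this is a fixed Banach algebra.

If $M$ is replaced by $P_0$, then $\sigma^2\one$ is a solution. The scaled linearization there is
\[
1-3\sech^2(\xi/2)(1-\partial_\xi^2)^{-1}P_0.
\]
The second term is compact by Montel's theorem, because it widens the strip and gains two powers of $k$. The linearization is injective, because the only decaying solutions of $-R''+R=3\sech^2(\xi/2)R$ are odd. Hence it is invertible.

By \eqref{symbol}, restoring $M_1$ changes the scaled multiplier by $\OO(\ep^2\sing)$. This is $\OO(\ep)$ in operator norm. It is $\OO(\ep^2)$ when applied to $\sigma^2\one$, since $\pi>3$. The contraction principle gives a locally unique, and hence real, solution within $\OO(\ep^2)$ of $\sigma^2\one$. The bound on $S:=\chi\K Q$ follows from \eqref{symbol}.

The same argument works in the same space for complex $\ep'$ with $|\ep'-\ep|\le b\ep$, and it yields a holomorphic family. For real $\ep'$ this family is $S_{\ep'}$, since local uniqueness also holds with a narrower strip and a smaller exponent.

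\subsection{Convolution estimates}
Write $\hat{\mathsf Q}=\widehat{\sigma^2}\,q$ and $q=\one+\beta$. Let $l$ run over the line $\im l=\frac12\im k$, and put $m:=k-l$ and $d:=|l|+|m|-|k|$. Then
\[
q(k)=\int p_k(l)\,(Mq)(l).(Mq)(m)\,dl,\qquad p_k(l):=\frac{\hat\sigma(l)\hat\sigma(m)}{2\pi\widehat{\sigma^2}(k)}.
\]
Since $\int p_k=1$, this is
\begin{equation}\label{beta}
\beta(k)=\int p_k(l)\big[2P_0\beta(l)+2(M_1q)(l)+\tilde\beta(l).\tilde\beta(m)\big]\,dl,\qquad\tilde\beta:=P_0\beta+M_1q.
\end{equation}
By \eqref{sigma hat}, $|p_k(l)|\le C\jb l\jb m\jb k^{-3}e^{-\pi d/\ep}$. As $|k|/\ep\to\infty$, the measure $|p_k|\,dl$, in the variable $x=\re l/\re k$, tends to $6x(1-x)\,dx$ on $[0,1]$.

For $1\le L\le1/(2\ep)$, define
\[
w(k):=\jb k^2\varpi(L|k|)e^{\phi(k)/(2\ep)},\qquad\varpi(s):=\frac{e^s}{(1+s/3)^3},\qquad\phi(k):=\max\{|k|-k_c,0\}.
\]
Let $\|\beta\|_L:=\sup|\beta|/w$, using the maximum norm on $\C^\nn$.

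\begin{lemma}\label{convolution}
There are $C$ and $R$, independent of $L$ and of small $\ep$, such that
\begin{align}
2\int|p_k|w(l)\,dl&\le\tfrac45w(k)\quad\text{if }|k|\ge R\ep,\label{conv1}\\
\int|p_k|\sing(l)\jb l^2\,dl&\le Cw(k),\label{conv2}\\
\int|p_k|\sing(l)w(l)\big[\min\{\jb l,1\}^2+\sing(m)w(m)\big]\,dl&\le CL^{-1}w(k).\label{conv3}
\end{align}
The same holds for $\ep=0$ and $0<k\le k_*$, with $p_k=6lm/k^3$ on $[0,k]$ and $w=k^2\varpi(Lk)$.
\end{lemma}

\begin{proof}
We have $|l|\le|k|+d/2$ and $0\le(\log\varpi)'\le1$. Thus $w(l)\le w(k)\jb l^2\jb k^{-2}e^{d/(2\ep)}$. Since $12\int_0^1x^3(1-x)\,dx=3/5$, dominated convergence gives \eqref{conv1}.

For the other estimates we claim that
\begin{equation}\label{key}
|p_k(l)|\,\sing(l)\sing(m)\,e^{(\phi(l)+\phi(m)-\phi(k))/(2\ep)}\le C\jb k^{-1}e^{-2d/\ep}.
\end{equation}
Let $g:=\phi(|l|+|m|)-\phi(l)-\phi(m)\ge0$. The exponential on the left is at most $e^{(d-g)/(2\ep)}$. If $|k|\le k_c/2$, then $\sing(l)$ and $\sing(m)$ are at most $C(1+d/\ep)$, and \eqref{key} follows. For $|k|\ge k_c/2$, note that $g$ is $1$-Lipschitz in $|l|$ and equals $\min\{|m|,k_c\}$ at $|l|=k_c$. Hence $\sing(l)\jb m\le C(1+|m|)(1+g/\ep)$, and likewise with $l$ and $m$ exchanged. This again gives \eqref{key}.

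Now use $\jb l,\jb m\le\jb k(1+d/\ep)$. Then \eqref{conv2} is immediate from \eqref{key}. The first term of \eqref{conv3} is at most
\[
Cw(k)\int\frac{\varpi(L|l|)}{\varpi(L|k|)}e^{-d/\ep}\,dl\le CL^{-1}w(k).
\]
In the second term we may assume $|m|\le|l|$. Then
\[
\varpi(L|l|)\varpi(L|m|)\le C\varpi(L|k|)e^{d/(2\ep)}(1+L|m|)^{-3},
\]
so that term is at most $Cw(k)\int\jb m(1+L|m|)^{-3}\,dm\le CL^{-2}w(k)$. For $\ep=0$ the proof is the same, with $d=g=0$.
\end{proof}

By \eqref{symbol}, $|\tilde\beta|\le C(1+\|\beta\|_L)\sing w$. So for $|k|\ge R\ep$ the right side of \eqref{beta} is bounded by
\begin{equation}\label{closed}
\big(C+\tfrac45\|\beta\|_L+CL^{-1}(1+\|\beta\|_L)^2\big)w(k).
\end{equation}

\subsection{Proofs of Lemma \ref{volterra lemma} and Proposition \ref{core}(ii)}\label{B3}
For $\ep=0$, equation \eqref{beta} is \eqref{volterra}. By \eqref{closed} and Lemma \ref{convolution}, for large $L$ its right side maps a ball of any large fixed radius into itself, with Lipschitz constant $\frac45+C/L$. This proves existence. It also proves uniqueness, since a function that is $\OO(k^2)$ has $\|\cdot\|_L$ bounded independently of $L$.

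After the rescaling $k=k_*x$, the parameters enter only through
\[
(1-x)x^{-2}\big(M_0(k_*x)-P_0\big)\in C([0,1]).
\]
This function is analytic in the parameters on the stated sets, by Appendix \ref{dispersion appendix}. For the diatomic lattice at $\mu=1$ we use here that $k_*<3<\pi$; see Appendix \ref{generic appendix}. Hence the fixed point and $\Theta$ are analytic.

Now let $\ep>0$. Appendix \ref{B1} gives $|\beta|\le C\ep^2e^{(\pi-3)|k|/\ep}$. It follows that $|\beta|\le Cw$ for $|k|\le R\ep$, that $\|\beta\|_{1/(2\ep)}\le C$, and that $\|\beta\|_L$ is finite and continuous in $L$. By \eqref{closed},
\[
\|\beta\|_L\le C+CL^{-1}(1+\|\beta\|_L)^2.
\]
Decreasing $L$ continuously from $1/(2\ep)$ to a large fixed value $L_0$, we obtain $\|\beta\|_{L_0}\le C$. That is,
\[
|q(k)-\one|\le C\jb k^2e^{L_0|k|}e^{\phi(k)/(2\ep)}.
\]
With \eqref{sigma hat}, this gives the first claim of Proposition \ref{core}(ii).

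Along any sequence $\ep\to0$, set $\Delta(k):=\limsup|q(kk_c/k_*)-q_0(k)|$ for $0<k\le k_*$. Then $\Delta\le Ck^2$. By \eqref{key} the integrands in \eqref{beta} are bounded uniformly in $\ep$, and the part of the integral outside $[0,k]$ tends to zero. Fatou's lemma and the Lipschitz estimate at $\ep=0$ give $\|\Delta\|_L\le(\frac45+C/L)\|\Delta\|_L$. So $\Delta=0$, and $q(k_c)\to q_0(k_*)$.

The upper left block of $\pi_{\omega_+}$ is $P_+/2$ in the translated variables. Also $\widehat{\sigma^2}(k_c)=(1+o(1))48\pi\gamma^2c_0^{-2}k_*^3\delta$. The second claim follows.

\subsection{Proof of Proposition \ref{ripple}}
For $\hat g$ holomorphic in $|\im k|\le\ep/4$, put
\[
\|g\|_*:=\sup e^{2|k-k_c|/\ep}|\hat g(k)|,\qquad
\mathcal Gg(\xi):=\frac1{2\pi}\int_{\im k=-\ep/4}\K(k)\hat g(k)e^{ik\xi}\,dk.
\]
Then $(c\partial_\xi+J)\mathcal Gg=-Jg$. Let $\mathcal G^\flat$ be the same integral restricted to $|\re k-k_c|\le0.9k_c$. On this segment $|\K|\le C/\ep$, and on the whole line $|\K|\le C/\ep^2$. Consider
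\begin{equation}\label{g equation}
g=g_0+2N\big(S,\ A\eb(k_c)e^{ik_c\xi}+\mathcal G^\flat g\big),\qquad\hat g_0:=G\hat Q.
\end{equation}
Proposition \ref{core} gives $\|g_0\|_*\le C\delta$ and $|\hat S|\le C\ep e^{-3|k|/\ep}$. Hence the term containing $A$ has norm $\OO(\ep|A|)$, and $g\mapsto N(S,\mathcal G^\flat g)$ has operator norm $\OO(\ep)$. A Neumann series solves \eqref{g equation}. The solution is complex affine in $A$, and $\|g-g_0\|_*\le C\ep(\delta+|A|)$.

Set $Y:=2\re\mathcal Gg$. Since $2\re g_0=(1-\chi)Q$ and $(c\partial_\xi+J)S=-J\chi Q$, we find
\[
\varrho=4JN\big(S,\re(\mathcal G-\mathcal G^\flat)g\big),\qquad|(\mathcal G-\mathcal G^\flat)g|\le\ep^{-C}\delta e^{-1.8k_c/\ep}e^{\ep\xi/4}.
\]
This proves (i), because $1.8/\pi>0.57$.

The first bound in (ii) is immediate. For the second, move the contour to $\im k=\ep/4$. The residue at $-k_c$ is $o(\delta^2)$. The residue at $k_c$ changes the amplitude from $A$ to
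\[
A+\frac{ick_c}{c-v(k_c)}\eb(k_c)^*\hat g(k_c)=:\tau(A-\Gamma).
\]
This defines $\tau=1+\OO(\ep)$ and $\Gamma$, and
\[
|\Gamma|=\frac{ck_c}{c-v(k_c)}|\eb(k_c)^*\hat Q(k_c)|+\OO(\ep\delta).
\]
Proposition \ref{core}(ii) and \eqref{core bounds} now give the first claim of (v). Part (iv) follows from Parseval's identity, which bounds the integral by $\ep^{-C}\delta e^{-2k_c/\ep}$.

Keep the contours and the norm fixed, and let $\ep'$ be complex with $|\ep'-\ep|\le b\ep$. The construction is holomorphic in $\ep'$, and $k_c$ moves by only $\OO(\ep^2)$. Proposition \ref{core}(i) still gives $\|g\|_*\le Ce^{-3k_*/\ep}\le\delta^{0.95}$. Letting the segment in $\mathcal G^\flat$ move holomorphically with $\ep'$ does not affect these bounds, provided $b$ is small and the strip in $\|\cdot\|_*$ is taken to contain that segment: on $|\ep'-\ep|\le\ep^2$ it need only be translated vertically by $\OO(\ep^2)$ and widened by $\OO(\ep^3)$, and $\hat S=\chi\K\widehat{N(S,S)}$ obeys the same bound on the wider strip $|\im k|\le3\ep/4$.

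Cauchy's estimate on this smaller disc now gives (iii). For $\xi\ge0$ one first moves the contour to $\im k=-\ep/200$. For $\tau$, the first term of the Neumann series depends only on $\hat S(0)$ and $k_c$, and its derivative is $\OO(1)$ by \eqref{core bounds}. The remaining terms are $\OO(\ep^2)$ on the disc, so $|\tau'|\le C$.

Finally, $\Gamma$ is bounded by $1$ on the disc $|\ep'-\ep|\le\ep^2$ and by $C\delta$ on its real diameter. The two-constants theorem bounds it by $C\delta^{1-C\ep}\le C\delta$ on $|\ep'-\ep|\le\ep^3$. Cauchy's estimates complete the proof of (v).

\subsection{Proof of Proposition \ref{generic}}\label{generic appendix}
By Lemma \ref{volterra lemma}, the first two claims follow once we show that $\Theta$ does not vanish identically.

\subsubsection{The MiM lattice}
Fix $\nu>4$. At $\mu=0$ we have $P_+=0$ and $M_0\ge0$, with only isolated zeros. So $q_0$ cannot have a first zero in \eqref{volterra}. Hence $q_0(k_*)>0$ at $\mu=0$, and by continuity for small $\mu$.

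For $\mu>0$ we have $\omega_-^2\le4c_0^2\sin^2(k/2)$ with $c_0<1$. Thus $P_+(k_*)>0$ unless $k_*\in2\pi\Z$, that is, unless $\nu(1+\mu)\in2\pi\Z$. So $\Theta>0$ for all small $\mu>0$.

\subsubsection{The diatomic lattice}
We expand at $\mu=1$. By uniqueness the two components of $q_0$ are complex conjugates. Write the second as $e^{i\vartheta/2}(q_-+iq_+)$ with $q_\pm$ real, and write $M_0=M_-P_-+M_+P_+$ with $M_\pm$ scalar. Then $\Theta=2q_+(k_*)^2$. With $B:=M_-q_-+iM_+q_+$, equation \eqref{volterra} becomes
\begin{equation}\label{dimer volterra}
(q_-+iq_+)(k)=\int_0^kp_k(l)\,e^{i(\vartheta(l)+\vartheta(m)-\vartheta(k))/2}B(l)B(m)\,dl.
\end{equation}
At $\mu=1$ we have $\vartheta=0$ and $q_+=0$. In terms of $y:=k/4$,
\[
M_-=\frac{y^2\sin^2y}{3(y^2-\sin^2y)},\qquad M_+=-\frac{y^2\cos^2y}{3(\cos^2y-y^2)},\qquad y_*=\cos y_*<\frac34.
\]
The inequalities $\sin^2y\ge y^2-y^4/3$ and $\csc^2y-y^{-2}\ge1/3$ give $1-y^2/3\le M_-\le1$. Since $\int p_k\,(l^2+m^2)\,dl=\frac35k^2$, the Picard iteration preserves the bounds $1-\frac56y^2\le B\le1$. Therefore $\frac{17}{32}\le B(l)B(m)\le1$.

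Differentiating the imaginary part of \eqref{dimer volterra} at $\mu=1$ shows that $\zeta:=\partial_\mu q_+$ solves $\zeta=F+\mathcal T\zeta$, where
\begin{align*}
F(k)&:=-\frac14\int_0^kp_kB(l)B(m)\Big[\tan\frac k2-\tan\frac l2-\tan\frac m2\Big]\,dl,\\
\mathcal T\zeta(k)&:=2\int_0^kp_kB(m)M_+(l)\zeta(l)\,dl.
\end{align*}
For fixed $l/k\in(0,1)$ the bracket is positive and increasing in $k$, because the tangent has nonnegative Taylor coefficients. Hence $|F(k_*)|\ge\frac{17}{32}\sup|F|>0$.

Since $\cos y\ge y_*$, we have $|M_+|\le\frac13y^2/(1-y^2/y_*^2)$. So in the supremum norm,
\[
\|\mathcal T\|\le4y_*^2\int_0^1\frac{x^3}{1+x}\,dx\le\frac94\Big(\frac56-\log2\Big)<\frac13.
\]
Thus $|\zeta-F|\le\frac12\sup|F|$, and $\zeta(k_*)\ne0$. Consequently $\Theta>0$ for $\mu<1$ near $1$.

\subsubsection{Conclusion}
In the MiM case, the values of $\kappa$ for which $\Theta$ vanishes identically in $\mu$ form a discrete set, by analyticity. Fix any other $\kappa$, or consider the diatomic lattice. Then $k_*$ is continuous in $\mu$ and tends to infinity as $\mu\to0$. Also $\omega_+''>0$ on $2\pi\Z$ in the MiM case and on $\pi+2\pi\Z$ in the diatomic case. So Hypothesis \ref{hyp}(ii) holds on open intervals accumulating at $0$, and (iii) removes only isolated points from them.

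\section{The Proof of Proposition \ref{linear}}\label{linear appendix}

The first claim follows from \eqref{core bounds}, since after scaling the Gram matrix of $Z_1$ and $Z_2$ tends to that of $\partial_\xi\sigma\,\ab$ and $\partial_\ep\sigma\,\ab$.

The substitution $(j,t)\mapsto(-j,-t)$ replaces $J(k)$ by $-J(-k)$ and $S(\xi)$ by $S(-\xi)$. It preserves the frequencies, the projection $\pi_{\omega_-}(0)$, and our estimates on $S$. So we may prove the remaining claims for $t\ge0$ with the weight $e^{a\xi}$.

\subsection{The resolvent in the moving frame}
On $L^2(\R,e^{2a\xi}d\xi)$, let $\mathcal A_0:=c\partial_\xi+J$ and $\mathcal A:=\mathcal A_0+2JN(S,\cdot)$. The symbol of $(\lambda-\mathcal A_0)^{-1}$ is
\[
\sum_\omega\frac{\pi_\omega(z)}{\lambda-icz+i\omega(z)},\qquad z=k+ia.
\]
Let $\re\lambda\ge-b\ep^3$ and $|\im\lambda|\le\pi c$. We have $\im\omega(z)=a\omega'(k)-a^3\omega'''(k)/6+\OO(a^5)$ and $|\omega_-'''|\le6\gamma+C\sin^2(k/2)$. By Lemma \ref{dispersion}, the real part of the denominator is at least a multiple of $\ep(\ep^2+\sin^2(k/2))$ for $\omega=\pm\omega_-$. It is at least a multiple of $\ep$ for $\omega=\pm\omega_+$, and also for $\omega=-\omega_-$ near $k=0$. Near $2\pi\Z\setminus\{0\}$, the acoustic denominators have imaginary part at least $\pi c/2$ in modulus. So every term is $\OO(1/\ep)$, except the one with $\omega=\omega_-$ and $k$ near $0$.

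Rescale $\xi$ by $\ep$ and put $\lambda=\ep^3\tilde\lambda$. In the scaled wave number $\tilde k$, the remaining denominator has real part at least a multiple of $\ep^3(1+\tilde k^2)$. Expanding it for bounded $\tilde k$, we obtain
\[
\ep^3(\lambda-\mathcal A_0)^{-1}-\mathcal R_0\pi_{\omega_-}(0)\to0,\qquad
\ep^2(\lambda-\mathcal A_0)^{-1}J+c_0\partial\mathcal R_0\pi_{\omega_-}(0)\to0
\]
in operator norm and uniformly in $\lambda$. Here $\mathcal R_0:=(\tilde\lambda-\gamma\partial+\gamma\partial^3)^{-1}$. Also $\ep^{-2}S\to3\gamma c_0^{-1}\sech^2(\xi/2)\ab$ uniformly, and $2\pi_{\omega_-}(0)N(\ab,\ab)=\ab$. The limiting operator on the span of $\ab$ is therefore
\[
\gamma\partial\big(1-\partial^2-3\sech^2(\xi/2)\big).
\]

Pego and Weinstein \cite[Section 2]{pw} proved that on $L^2(e^{2\alpha\xi}d\xi)$, $0<\alpha<1/\sqrt3$, the only spectrum of this operator in some half-plane $\re\tilde\lambda\ge-b$ is the eigenvalue $0$, with algebraic multiplicity two. Moreover $\|\partial\mathcal R_0\|\to0$ as $|\tilde\lambda|\to\infty$. We pass to the limit in
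\[
(\lambda-\mathcal A)^{-1}=\big(1-2(\lambda-\mathcal A_0)^{-1}JN(S,\cdot)\big)^{-1}(\lambda-\mathcal A_0)^{-1}.
\]
It follows that $\|(\lambda-\mathcal A)^{-1}\|\le C\ep^{-3}$ in our region outside the disc $|\lambda|<b\ep^3/2$. The Riesz projection for this disc converges in norm, so it has rank two.

\subsection{The monodromy operator}
Let $\mathcal U(t,s)$ be the linearized evolution and let $\mathcal M:=\mathsf S\,\mathcal U(1/c,0)$. The substitution $\xi=j-X(t)$ identifies sequences depending on $t\in[0,1/c]$ with functions on $\R$. Given a sequence $f$, put
\[
F(t):=c\,\mathcal U(t,1/c)\mathsf S^{-1}f,\qquad r:=e^{\lambda t}(\lambda-\mathcal A)^{-1}(e^{-\lambda t}F).
\]
Then $r$ solves the linearized equation with forcing $F$, and $\mathsf Sr(1/c)=e^{\lambda/c}r(0)$. Thus $(e^{\lambda/c}-\mathcal M)r(0)=f$, with $\|r(0)\|\le C\ep^{-3}\|f\|$.

The operator $\mathcal M$ is a compact perturbation of $\mathsf Se^{J/c}$, whose spectral radius is less than $e^{-b\ep^3/c}$. So its spectrum in $|z|\ge e^{-b\ep^3/c}$ consists of eigenvalues of finite multiplicity. The map $f\mapsto\mathcal U(t,0)\mathcal M^{-ct}f$ embeds each generalized eigenspace into one of $\mathcal A$. Hence the corresponding spectral projection $\mathcal P$ has rank at most two. Contour integration gives
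\begin{equation}\label{decay}
\|\mathcal M^n(1-\mathcal P)\|\le\ep^{-C}e^{-b\ep^3n/c},\qquad n\ge0.
\end{equation}

The wave $S(j-X(t))$ solves \eqref{lattice} up to the error $J(1-\chi)Q$. By Proposition \ref{core}(i), this error and its derivatives in $\xi$ and $\ep$ are $\OO(\delta^{0.9})$ in our norm. So $Z_1$ and $Z_2-2\gamma\ep tZ_1$ solve the linearized equation over one period up to the same error. In particular,
\[
\mathcal MZ_1=Z_1+\OO(\delta^{0.9}),\qquad\mathcal MZ_2=Z_2-(2\gamma\ep/c)Z_1+\OO(\delta^{0.9}).
\]
By \eqref{decay}, $1-\mathcal M$ has an inverse of norm at most $\ep^{-C}$ on the range of $1-\mathcal P$. Hence $(1-\mathcal P)Z_i=\OO(\delta^{0.8})$. So $\mathcal PZ_1$ and $\mathcal PZ_2$ form a basis of the range of $\mathcal P$, in which $\mathcal M$ is within $\OO(\delta^{0.8})$ of a unipotent triangular matrix. Its powers up to $c\ep^{-6}$ are bounded by $\ep^{-C}$. Together with \eqref{decay}, this proves the proposition.

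\section{Construction of the Wake}\label{wake appendix}

We prove Theorem \ref{wake}. On $\R\times[1,\infty)$ put $\rho:=t+|x|$. Let $\Sy^p$ be the class of smooth functions with $\partial_{x,t}^\alpha f=\OO(\rho^{-p-|\alpha|+})$ for all $\alpha$. All bounds below are uniform in $T_0$.

\subsection{The rays}
Let $\bar X(t):=\int_0^t\bar c$. The ray emitted at time $s$ meets the line $t=0$ at $x_0(s):=\bar X(s)-s\bar v(s)$. Since $dk_c/d\ep=-2\gamma\ep k_c/(c-v(k_c))$, we have $\dot{\bar k}\asymp\bar\ep^3/s$. Hence $x_0'(s)\to c_0-v(k_*)>0$.

For large $s$, define $k^0(x_0(s)):=\bar k(s)$. Extend $k^0$ to an increasing function on $\R$ whose values lie in a small interval about $k_*$ on which $v'>0$. We do this so that
\[
(k^0)'\asymp\frac1{(2+|x_0|)\log^3(2+|x_0|)},\qquad\partial^mk^0=\OO\big((2+|x_0|)^{-m+}\big).
\]
Define $k(x,t):=k^0(x_0)$, where $x=x_0+tv(k^0(x_0))$. The Jacobian of this map is $\mathcal J:=1+tv'(k^0)(k^0)'\ge1$; this is where Hypothesis \ref{hyp}(ii) is used. We have $k_t+v(k)k_x=0$ and $0<k_x\le C/t$.

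Note that $(2+|x_0|)\mathcal J=\rho^{1+o(1)}$ and $\partial_x=\mathcal J^{-1}\partial_{x_0}$. By the chain rule, any function of $x_0$ with the derivative bounds of $k^0$ lies in $\Sy^0$. Likewise $\log\mathcal J\in\Sy^0$ and $k_x^{\pm1/2}\in\Sy^{\pm1/2}$.

Let $\theta_x=k$ and $\theta_t=-\omega_+(k)$. Since $\omega_+(\bar k)=\bar c\bar k$, we may normalize $\theta(\bar X(t),t)=0$ for large $t$.

We will solve transport equations from infinity. If $V$ is $v(k(x,t))$ or $\pm c_0$, and $f\in\Sy^p$ with $p>1$, then
\begin{equation}\label{transport}
g(x,t):=-\int_0^\infty f(x+sV,t+s)\,ds
\end{equation}
solves $g_t+Vg_x=f$ and lies in $\Sy^{p-1}$. Indeed, $\rho$ at the displaced point is comparable to $\rho+s$, and $\partial^\alpha(x+sV)=\OO((\rho+s)\rho^{-|\alpha|+})$.

\subsection{The leading order wave}
For a real finite sum $\sum_nW_n(x,t)e^{in\theta}$, the residual in \eqref{lattice} is $\sum_nF_ne^{in\theta}$, where
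\[
F_n=(\partial_t-in\omega_+(k)-J_n)W_n-J_n\sum_lN(W_l,W_{n-l}),\qquad J_n:=e^{-in\theta}Je^{in\theta}.
\]
For $B\in\Sy^p$, Taylor's theorem gives
\[
J_nB=J(nk)B-iJ'(nk)B_x-\tfrac i2nk_xJ''(nk)B\mod\Sy^{p+2}.
\]
By Lemma \ref{dispersion}, the matrix $\mathcal L_n:=-in\omega_+(k)-J(nk)$ is invertible for $|n|\ge2$. The kernel of $\mathcal L_1$ is spanned by $\eb$. Let $\Pi_0$ be the orthogonal projection onto $\ker J(0)$. We call $\eb^*F_1$, its conjugate, and $\Pi_0F_0$ the \emph{resonant} parts of the residual.

For a scalar $A\in\Sy^{1/2}$ and a real $\mathsf m\in\Sy^1$ with values in $\ker J(0)$, put
\[
\mathcal W[A,\mathsf m]:=2\re\big(A\eb e^{i\theta}+A^2\eb_2e^{2i\theta}\big)+|A|^2\eb_0+\mathsf m,
\]
where $\eb_2:=\mathcal L_2^{-1}J(2k)N(\eb,\eb)$ and $\eb_0:=-2(1-\Pi_0)N(\eb,\bar\eb)$. The nonresonant parts of its residual lie in $\Sy^{3/2}$, and
\begin{align}
\eb^*F_1&=A_t+vA_x+\tfrac12v_xA+i\big(\mathsf g|A|^2+\omega_+\mathsf n\cdot\mathsf m\big)A&&\mod\Sy^2,\label{first}\\
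\Pi_0F_0&=\mathsf m_t+\mathsf C\,\partial_x\big(\mathsf m+|A|^2\mathsf n\big)&&\mod\Sy^{5/2}.\label{mean}
\end{align}
Here $v=v(k)$ and $\mathsf n(k):=2\Pi_0N(\eb,\bar\eb)$, which is real. The matrix $\mathsf C:=i\Pi_0J'(0)\Pi_0$ is real and symmetric, with eigenvalues $\pm c_0$ on $\ker J(0)$. The coefficient
\[
\mathsf g(k):=2\omega_+\big(N(\eb,\eb)^*\eb_2+N(\eb,\bar\eb)\cdot\eb_0\big)
\]
is real because $\mathcal L_2^{-1}J(2k)$ is Hermitian. To derive \eqref{first}, we used $k_t+vk_x=0$ together with $v=\eb^*iJ'\eb$ and $v'=\eb^*iJ''\eb+2\eb^*(iJ'-v)\eb'$.

Since $(k_x)_t+(vk_x)_x=0$, the right sides of \eqref{first} and \eqref{mean} vanish for
\[
A:=\alpha(x_0)\sqrt{k_x}\,e^{i\beta},\qquad\mathsf m:=|A|^2\mathsf m_0,\qquad
\beta:=-\frac{\alpha^2(\mathsf g+\omega_+\mathsf n\cdot\mathsf m_0)}{v'(k)}\log\mathcal J,
\]
where $\mathsf m_0:=(v-\mathsf C)^{-1}\mathsf C\mathsf n$. We choose $\alpha=0$ for $x_0\le x_0(T_0/4)$ and otherwise
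\[
\alpha(x_0(s)):=\psi\Big(\frac{4s}{T_0}-1\Big)\bigg(\frac{(1+\eta(s)^2)E'(\bar\ep(s))}{|(dk_c/d\ep)(\bar\ep(s))|}\bigg)^{1/2}.
\]
This function is bounded and lies in $\Sy^0$. So $\beta\in\Sy^0$, $A\in\Sy^{1/2}$, and $|A|\le Ct^{-1/2}$.

On the trajectory $\bar X$ we have $k_x=\dot{\bar k}/(\bar c-\bar v)$. Hence \eqref{law} gives
\begin{equation}\label{match}
|A(\bar X(t),t)|^2=(1+\eta^2)|\bar\Gamma|^2,\qquad t\ge T_0/2.
\end{equation}
Since $|A|^2dx=\alpha^2dk$, the rays emitted between times $s_1<s_2$ satisfy
\begin{equation}\label{ray energy}
\int|A|^2\,dx\le2\big(E(\bar\ep(s_1))-E(\bar\ep(s_2))\big).
\end{equation}

\subsection{Corrections of all orders}
Say that a residual has order $p$ if its nonresonant parts lie in $\Sy^p$, while $\eb^*F_1\in\Sy^{p+1/2}$ and $\Pi_0F_0\in\Sy^{p+1}$. The residual of $\mathcal W[A,\mathsf m]$ has order $3/2$. We raise any order $p\ge3/2$ to $p+1/2$ in two steps.

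First, invert the matrices $\mathcal L_n$ off their kernels. This gives a correction in $\Sy^p$ that moves the nonresonant parts into $\Sy^{p+1/2}$. It changes $\eb^*F_1$ only within $\Sy^{p+1/2}$. It changes $\Pi_0F_0$ only within $\Sy^{p+1}$, because $\Pi_0J_0$ gains one order.

Second, add the derivative of $\mathcal W$ at $(A,\mathsf m)$ in a direction $(B,\mathsf m')\in\Sy^{p-1/2}\times\Sy^p$. This changes the nonresonant parts within $\Sy^{p+1/2}$. It changes the resonant parts by the linearizations of \eqref{first} and \eqref{mean}, modulo $\Sy^{p+1}$ and $\Sy^{p+3/2}$ respectively. Products of the new correction with itself or with earlier corrections fall into these remainders, since all corrections lie in $\Sy^1$ for $|n|=1$ and in $\Sy^{3/2}$ for $|n|\ne1$.

Write $B=B_0+i\phi A$ with $B_0=\sqrt{k_x}\,e^{i\beta}B_1$ and $\phi$ real. The resonant parts are cancelled if
\begin{align*}
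(\partial_t+v\partial_x)B_1&=-k_x^{-1/2}e^{-i\beta}\,\eb^*F_1,\\
(\partial_t+\mathsf C\partial_x)\mathsf m'&=-\Pi_0F_0-2\mathsf C\,\partial_x\big(\re(\bar AB_0)\mathsf n\big),\\
(\partial_t+v\partial_x)\phi&=-2\mathsf g\re(\bar AB_0)-\omega_+\mathsf n\cdot\mathsf m'.
\end{align*}
This system is triangular. Formula \eqref{transport} solves it with $B_1,\phi\in\Sy^{p-1}$ and $\mathsf m'\in\Sy^p$, which completes the induction.

Given $p$, stop when the residual $F$ is $\OO(\rho^{-p-4})$, and restrict to $x\in\Z$. Add $\int_t^\infty\sum_j\Pi_0F_j\,ds$ to the approximate solution at the site $j=0$, and call the result $W_{\rm app}$. Its residual obeys $\Pi_0\sum_jF_j=0$. Since $J(k)^{-1}=\sum_\omega i\pi_\omega/\omega$, we get $\|J^{-1}F\|_{\ell^2}\le C\sum_j(1+|j|)|F_j|$. Therefore
\[
\dot W_{\rm app}=J\big(W_{\rm app}+N(W_{\rm app},W_{\rm app})+f\big),\qquad\|f\|_{\ell^2}\le C_pt^{-p}.
\]

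Let $W_I:=\Pi_+\big(2\re(W_1e^{i\theta})\big)$ and $W_{II}:=W_{\rm app}-W_I$. The operator $\Pi_+$ is convolution with an exponentially decaying kernel, and $W_1$ is parallel to $\eb$ modulo $\Sy^{3/2}$. So $(1-\Pi_+)(W_1e^{i\theta})=\OO(\rho^{-3/2+})$. Using $|A|\le Ct^{-1/2}$ and the equation for the first harmonic, we obtain
\begin{equation}\label{sharp}
\|W_I\|_{\ell^\infty}\le Ct^{-1/2},\qquad\|W_{II}\|_{\ell^\infty}\le Ct^{-1},\qquad\|(\partial_t-J)W_I\|_{\ell^\infty}\le Ct^{-3/2}.
\end{equation}
The corrections contribute to these bounds only at relative order $t^{-1/2+}$. Hence $C$ is independent of $p$, once $t$ exceeds a threshold that depends on $p$.

\subsection{The exact solution}
We seek $W=W_{\rm app}+w$ with $w=Jz$ and
\[
\dot z=Jz+2N(W_{\rm app},w)+N(w,w)-f.
\]
A direct estimate would allow growth like $e^{C\sqrt t}$, so we use a normal form \cite{shatah}. As in \cite{schneider}, the obstacle is the resonance at zero acoustic wave number. We remove it by letting the normal form for $w$ act on $z$.

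Define a bilinear multiplier $\mathcal B$, for inputs with wave numbers $k$ and $l$, by the symbol
\[
\sum\frac{2\,\omega_2(l)\,\omega_3(k+l)}{i\big(\omega_1(k)+\omega_2(l)-\omega_3(k+l)\big)}\;\pi_{\omega_3}(k+l)\,N\big(\pi_{\omega_1}(k)\,\cdot\,,\pi_{\omega_2}(l)\,\cdot\,\big).
\]
The sum runs over $\omega_1=\pm\omega_+$ and over all four branches for $\omega_2$ and $\omega_3$.

By Lemma \ref{dispersion}, a denominator can vanish only if, up to sign, it is
\[
\omega_+(k)-\omega_+(k+l)\pm\omega_-(l)\qquad\text{or}\qquad\omega_+(k)-\omega_+(-l)\pm\omega_-(k+l).
\]
By the same lemma, each of these equals its acoustic frequency times a smooth factor of modulus at least $1/2$. That frequency cancels against the numerator. So the symbol is smooth and $2\pi$-periodic in both variables, and its Fourier series converges absolutely. Consequently
\begin{gather*}
\|\mathcal B(g,z)\|_{\ell^2}\le C\|g\|_{\ell^\infty}\|z\|_{\ell^2},\\
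\mathcal B(Jg,z)+\mathcal B(g,Jz)-J\mathcal B(g,z)=2JN(\Pi_+g,Jz).
\end{gather*}

The function $\tilde w:=w-\mathcal B(W_I,z)$ satisfies
\[
\dot{\tilde w}=J\tilde w+2JN(W_{II},w)+JN(w,w)-Jf-\mathcal B\big((\partial_t-J)W_I,z\big)-\mathcal B(W_I,\dot z-Jz).
\]
Put $\mathcal N:=\|\tilde w\|_{\ell^2}+t^{-1/2}\|z\|_{\ell^2}$, so that $\|w\|_{\ell^2}\le C\mathcal N$. Since $J$ is skew-adjoint, \eqref{sharp} gives
\[
|\dot{\mathcal N}|\le C_1t^{-1}\mathcal N+C\mathcal N^2+C_pt^{-p},
\]
with $C_1$ independent of $p$. Fix $p>C_1+4$, and then take $T_0$ large. The solution with $z(T)=0$ satisfies $\mathcal N\le Ct^{1-p}$ on $[T_0,T]$, by Gr\"onwall's inequality and continuity. Letting $T\to\infty$ along a subsequence, as in the proof of Theorem \ref{precise}, we obtain an exact solution with
\begin{equation}\label{wake expansion}
W=2\re(A\eb e^{i\theta})+\begin{cases}\OO(t^{-1+})&\text{in }\ell^\infty,\\ \OO(t^{-1/2+})&\text{in }\ell^2.\end{cases}
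\end{equation}

Sums and integrals of $|A|^2$ differ by $\OO(t^{-1+})$. Now put
\[
X_*:=\bar X-\frac{\beta(\bar X(t),t)-\arg\bar\Gamma}{\bar k}.
\]
Then $X_*-\bar X=\OO(t^{0+})$ and $\dot X_*=\bar c+\OO(t^{-1+})$. Parts (i) and (iii) of Theorem \ref{wake} follow from \eqref{wake expansion} and \eqref{ray energy}. For $|x-\bar X|\le2t^{1/4}$ we have
\[
\theta=\bar k(x-\bar X)+\OO(t^{-1/2}),\qquad A\eb=A(\bar X,t)\eb(\bar k)+\OO(t^{-5/4+}).
\]
Together with \eqref{match}, this proves part (ii).

\end{document}
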